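\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\Rem}{\mathrm{Rem}}
\newcommand{\err}{\mathrm{err}}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title{Hydrodynamic limit for a volume-preserving model of \\
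three-dimensional Young diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
We study a dynamics of periodic three-dimensional Young diagrams (lozenge
tilings) which is reversible under their canonical ensembles: a unit cube
leaves a corner, walks on the surface, and settles at the first place where
it fits.  We show that, when space is scaled by $N$ and time by $N^4$, the
height variable converges to the solution of the fourth order equation of
surface diffusion $\partial_t\psi=-\Delta\dv\nabla\sigma(\nabla\psi)$, where
$\sigma$ is the surface tension of lozenge tilings.  The convergence holds
with a polynomial rate, for typical initial diagrams with a given profile, as
long as the solution is smooth and has no facet.  No smallness of the profile
is assumed.
\end{abstract}

\section{Introduction}

A three-dimensional Young diagram is a monotone pile of unit cubes.  Seen from
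the direction $(1,1,1)$, its surface is a lozenge tiling of the plane, and it
is the graph of an integer-valued height function.  The static theory of
these surfaces is well understood.  Cohn, Kenyon and Propp \cite{CKP} proved
that the number of surfaces of linear size $N$ with macroscopic profile $\psi$
is $\exp\{-N^2\int\sigma(\nabla\psi)+o(N^2)\}$ with an explicit surface
tension $\sigma$.  Cerf and Kenyon \cite{CK} found the limit shape under the
canonical ensemble, that is, the uniform measure on diagrams of a given volume.

A dynamic theory was started by Funaki and Sasada \cite{FS}, who obtained the
hydrodynamic limit of two-dimensional diagrams under creation and annihilation
of squares.  For three-dimensional diagrams, Laslier and Toninelli \cite{LT}
obtained it for the tower dynamics of \cite{LRS}, with periodic boundary
conditions and smooth profiles without facets; see \cite{AT} for a recent
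account.  These dynamics do not conserve the volume, they preserve the order
between surfaces, and their limit equations are of second order.  The dynamics
for the canonical ensemble was left aside in \cite[Remark 2.3]{FS}, and was
later proposed by Funaki \cite{F1}, \cite{F2} as a model of surface diffusion.
Following Mullins \cite{M}, one expects in this case an equation of fourth
order.  Such equations were derived for real-valued heights by Nishikawa
\cite{N} and, in one dimension, by Savu \cite{S}.  For solid-on-solid models
with integer heights, derivations based on a hypothesis of local equilibrium
are given in \cite{KDM}, \cite{MW}.

In this paper we prove the hydrodynamic limit for a canonical dynamics of
three-dimensional diagrams.  The mechanism is that of diffusion limited
kinetics \cite{BCF}: a cube detaches from a corner, performs a fast random
walk on the surface, and is captured by the first site where it can be added.
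The limit is the $H^{-1}$ gradient flow of $\int\sigma(\nabla\psi)$.  To our
knowledge, no hydrodynamic limit for a volume-preserving dynamics of Young
diagrams, in two or three dimensions, has been published.

We use the relative entropy method of Yau \cite{Y}.  The velocity of the
surface is the Laplacian of the density of walking cubes.  This density equals
$1+O(1/N)$, and the problem is to identify its \emph{correction} of order $1/N$
with $-\dv\nabla\sigma(\nabla\psi)$.  For real-valued heights one can
integrate by parts in the heights.  Our substitute is a summation by parts
along the growth process of Borodin and Ferrari \cite{BF} and Toninelli
\cite{T}, modified so as to conserve the volume.  Its weights are unbounded,
they are not controlled by the entropy, and they sit at single sites, where
the entropy production controls the density only up to a factor
$\sqrt{\log N}$.  Because of this factor, a qualitative one-block estimate is
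not sufficient for our argument.  We prove local equilibrium with a polynomial
error, and we control the large weights by a second summation by parts, of
Caccioppoli type.

In Section 2 we define the model and state the main result, Theorem
\ref{thm:main}.  In Section 3 we count diagrams with polynomial errors, and
deduce that a uniform diagram with an arbitrary boundary condition is flat on
most mesoscopic boxes of non-degenerate slope.  Section 4 gives the summation
by parts formula and computes the local averages which appear in it.  In
Section 5 we construct its conservative version.  Section 6 completes the
proof.

\section{Three-dimensional Young diagrams and main result}

We write $e_1,e_2$ for the unit vectors of $\Z^2$, $e=e_1+e_2$,
$\nabla_1,\nabla_2,\nabla_e$ for the corresponding forward differences, and
$\partial_e=\partial_1+\partial_2$.  We regard $\Z^2$ as a triangular lattice:
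$x\sim y$ if $x-y\in\{\pm e_1,\pm e_2,\pm e\}$.  Its Laplacian is
$\Delta_1g(x)=\sum_{y\sim x}(g(y)-g(x))$, and
$\Delta=\partial_1^2+\partial_2^2+\partial_e^2$ is the continuum counterpart.
When the triangles are drawn equilateral, $\Delta$ is $3/2$ times the usual
Laplacian.  We set $\T^2=(\R/\Z)^2$, $\T_N=(\Z/N\Z)^2$,
$\lan g\ran=N^{-2}\sum_{x\in\T_N}g(x)$ and $B_k(y)=y+[-k,k]^2$.

\subsection{Height functions and surface tension}

A \emph{height function} is a map $h:\Z^2\to\Z$ such that
$\nabla_1h,\nabla_2h,\nabla_eh\in\{0,1\}$.  It describes the monotone pile of
cubes $\{(i,j,k)\in\Z^3;\,k\le h(k-i,k-j)\}$.  We extend $h$ linearly to each
triangle.  Its gradient then takes the values $e_1,e_2,0$, which correspond to
the lozenges of types $1,2,3$.  The set of macroscopic slopes is
$$
\cT=\{s\in\R^2;\ s_1\ge0,\ s_2\ge0,\ s_3:=1-s_1-s_2\ge0\},
$$
with interior $\cT^\circ$, and the surface tension is
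$$
\sigma(s)=\frac1\pi\sum_{i=1}^3\int_0^{\pi s_i}\log(2\sin t)\,dt,\quad s\in\cT.
$$
Fix $\rho\in\cT^\circ$ and set $\rho_i^N=[N\rho_i]/N$, $i=1,2$.  Let $\Omega_N$
be the set of height functions for which the scaled height variable
$$
\tilde h(x)=\frac1N\big(h(x)-\rho^N\cdot x\big)
$$
is a function on $\T_N$.  For $\psi$ on $\T^2$, we put
$F(\psi)=\int_{\T^2}\sigma(\rho+\nabla\psi)$.  A function on $\T^2$ is regarded
as a function on $\T_N$ by evaluating it at $x/N$.

\subsection{Dynamics and main result}

Let $\Add(h)$ and $\Rem(h)$ be the sets of $x\in\T_N$ for which $h+1_x$,
respectively $h-1_x$, is a height function.  For every $x\in\Rem(h)$ and every
$y\sim x$, at rate $1$, the cube at $x$ is detached and put at $y$.  It then
performs, instantaneously, a simple random walk $(X_n)_{n\ge0}$ on $\T_N$ up to
the first time $\tau\ge0$ at which it is in $\Add(h-1_x)$, and it is added
there.  The generator is
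\begin{equation}\label{eq:gen}
L_Nf(h)=\sum_{x\in\Rem(h)}\sum_{y\sim x}
E_y\big[f(h-1_x+1_{X_\tau})-f(h)\big].
\end{equation}
The volume is conserved.  The rates are symmetric, as is seen by reversing the
path of the cube, so that the uniform measure on the diagrams of each given
volume is reversible.  We denote by $\mathbb{P}^N_\nu$ the law of the process
$h_t$ with generator $N^4L_N$ and initial measure $\nu$, and we set
$S(\nu)=-\sum_h\nu(h)\log\nu(h)$.

\begin{thm}\label{thm:main}
Let $\psi\in C^\infty([0,T]\times\T^2)$ be a solution of
\begin{equation}\label{eq:pde}
\left\{
\begin{aligned}
\partial_t\psi&=-\Delta\dv\big\{\nabla\sigma(\rho+\nabla\psi)\big\},\\
\psi(0,\cdot)&=\psi_0,\\
\rho+\nabla\psi&\in\cT^\circ\quad\text{on }[0,T]\times\T^2.
\end{aligned}
\right.
\end{equation}
Let $\nu^N$ be probability measures on $\Omega_N$ such that, for some
$\delta\in(0,1)$ and all large $N$,
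\begin{equation}\label{eq:ini}
\|\tilde h-\psi_0\|_\infty\le N^{-\delta}\quad\nu^N\text{-a.s.},\qquad
S(\nu^N)\ge-N^2F(\psi_0)-N^{2-\delta}.
\end{equation}
Then there exists $\alpha>0$ such that
\begin{equation}\label{eq:rate}
\sup_{0\le t\le T}\mathbb{E}^N_{\nu^N}
\big[\|\tilde h_t-\psi(t,\cdot)\|_\infty\big]\le N^{-\alpha}
\end{equation}
for all large $N$.  Moreover,
$\sup_{0\le t\le T}\|\tilde h_t-\psi(t,\cdot)\|_\infty\to0$ in probability.
\end{thm}

The condition on the entropy says that the initial diagram is typical among
those with profile $\psi_0$.

\begin{cor}\label{cor:main}
Let $0<\delta'<1$.  The uniform measure on
$\{h\in\Omega_N;\|\tilde h-\psi_0\|_\infty\le N^{-\delta'}\}$ satisfies
\eqref{eq:ini}.  In particular, the convergence holds for all deterministic
initial diagrams in this set, except for a fraction which tends to $0$.
\end{cor}

\begin{rem}
The equation \eqref{eq:pde} is quasilinear and parabolic.  By the standard
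theory, it has a smooth solution for a positive time whenever $\psi_0$ is
smooth and $\rho+\nabla\psi_0\in\cT^\circ$, and for all times if $\psi_0$ is
also close enough to a constant in $C^5$.  There is no maximum principle, and
we make no assertion after the slope reaches $\partial\cT$.
\end{rem}

\begin{rem}
The mobility in \eqref{eq:pde} is constant because the position of the walking
cube is a martingale.  We do not treat general non-gradient rates, diagrams
with frozen boundaries, or atypical initial diagrams.
\end{rem}

\subsection{Known facts on the equilibrium}

For a box $B$, we denote by $\mu_B$ the uniform measure on the height functions
which agree with a given one on $\partial B$ and outside $B$.  Statements
about $\mu_B$ are uniform in this boundary condition.  We use the following
facts, together with the formula \eqref{eq:CF} below.

\smallskip
(F1) (\cite{CKP}, \cite{KOS}, \cite{K})  We have
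$-\sigma(s)=\inf\{P(c)-\sum_is_i\log c_i\}$, where the infimum is over
$c_1,c_2,c_3>0$ with $\max c_i=1$, and $P(c)$ is the mean of
$\log|c_1\xi_1+c_2\xi_2+c_3|$ over $|\xi_1|=|\xi_2|=1$.  The function $\sigma$
is convex and $\frac12$-H\"older, and vanishes on $\partial\cT$.  In
$\cT^\circ$ it is negative and has a positive definite Hessian.  Hence
\begin{equation}\label{eq:convex}
\sigma(s)\ge\sigma(p)+\nabla\sigma(p)\cdot(s-p)+c|s-p|^2,\quad s\in\cT,
\end{equation}
with $c>0$ uniform for $p$ in compact subsets of $\cT^\circ$.

(F2) (\cite{KOS}, \cite{K})  For $s\in\cT^\circ$ there is a translation
invariant measure $\pi_s$ on height functions modulo constants, with mean slope
$s$, entropy $-\sigma(s)$ per site, and conditional laws $\mu_B$.  The
increments along a lattice line form a discrete sine process, so that their
sums are distributed as sums of independent Bernoulli variables \cite{HKPV}.
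By Hoeffding's inequality, the oscillation of $h(x)-s\cdot x$ on $B_k(0)$
exceeds $k^{2/3}$ with probability at most $Ce^{-ck^{1/3}}$, uniformly in $s$.

(F3) (\cite{CKP}, \cite{LRS})  Uniform measures on height functions are
stochastically increasing in the prescribed values.  Let
$d(x)=\max(0,x_1,x_2)=\max_{s\in\cT}s\cdot x$.  An integer-valued function on a
subset of $\Z^2$ satisfying $h(x)-h(y)\le d(x-y)$ has the maximal extension
$\min_y\{h(y)+d(x-y)\}$ to a height function, and similarly a minimal one.

(F4) (\cite{LRS}, \cite{RT}, \cite{W})  The dynamics which adds and removes
single cubes inside a box of radius $k\ge2$ is irreducible, and its inverse
spectral gap is bounded by a power of $k$, for all boundary conditions.  By
Cheeger's inequality, there is $C_0$ such that every function $\Phi$ of the
configuration $\xi$ in the box satisfies
$$
\sum_\xi|\Phi(\xi)-\mu_B[\Phi]|\le k^{C_0}\sum_\xi\sum_{x\in\Add(\xi)}
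|\Phi(\xi+1_x)-\Phi(\xi)|,
$$
where $x$ runs over interior sites.

\section{Asymptotic behavior of the number of diagrams}

From now on $N$ is large, and $C,c>0$ denote constants which may depend on
$\psi,\rho,T$ and $\delta$.  We fix a compact set $\cK\subset\cT^\circ$ whose
interior contains the range of $\rho+\nabla\psi$.  We use the scales
\begin{equation}\label{eq:scales}
\ell=[N^\gamma],\qquad r=\ell^2,\qquad R=\ell^6,\qquad\e=\ell^{-1/120},
\end{equation}
where $\gamma>0$ is so small that $R^{C_0+10}\le N^{1/4}$ and
$\e\ge N^{-\delta}$.  Let $s^k(y)\in\cT$ be the mean of $\nabla h$ over
$B_k(y)$.  It is determined by $h$ on $\partial B_k(y)$.  We abbreviate
$s^r(y)$ to $s(y)$.

A site $y$ is called \emph{good} if $s(y)\in\cK$ and the oscillation of
$h(x)-s(y)\cdot x$ is at most $\e r$ on $\partial B_r(y)$ and at most $10\e r$
on $B_r(y)$.  Otherwise it is \emph{bad}.  The aim of this section is
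Proposition \ref{prop:flat}.  The two lemmas which precede it are quantitative
forms of the bounds in \cite{CKP}.

\subsection{Upper and lower bounds}

\begin{lem}\label{lem:upper}
Let $Q$ be a box of radius $n\ge k^2$.  Then
$$
\sum_h\exp\Big\{\sum_{y\in Q\cap\Z^2}\sigma(s^k(y))\Big\}\le\exp\{Cn^2k^{-1/2}\},
$$
where $h$ runs over the support of $\mu_Q$.  The same holds for $Q=\T_N$ and
$n=N$, with $h$ running over
$\{h\in\Omega_N;|\lan\tilde h-\psi_0\ran|\le1\}$.
\end{lem}

\begin{proof}
Fix the values of $h$ on $\partial B_k(0)$, let $s=s^k(0)$, and let $\mathcal N$
be the number of extensions to $B_k(0)$.  They correspond to the perfect
matchings of the subgraph of the honeycomb lattice formed by the triangles of
the box which are not matched across its boundary.  Each matching has at most
$4k^2s_i$ dimers of type $i$.  Give these dimers the weight $c_i$, with
$\max c_i=1$.  All bounded faces of the subgraph are hexagons, so Kasteleyn's
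theorem bounds $\mathcal N\prod_ic_i^{4k^2s_i}$ by the absolute value of the
determinant of its weighted bipartite adjacency matrix.

This determinant is a minor, with $O(k)$ rows and columns deleted, of the
corresponding matrix on the torus of side $2k+1$.  The singular values of the
latter are $|c_1\xi_1+c_2\xi_2+c_3|$, with $\xi_j^{2k+1}=1$.  A minor is
bounded by the product of the corresponding number of largest singular values,
and hence by
$$
k^{Ck}\prod_{\xi_1,\xi_2}\max\{|c_1\xi_1+c_2\xi_2+c_3|,k^{-1/2}\}
\le\exp\{4k^2P(c)+Ck^{3/2}\}.
$$
Indeed, the logarithm of the factor is $Ck^{1/2}$-Lipschitz in $\xi$, and the
truncation changes its mean by $O(k^{-1/2})$ because one of the $c_i$ equals
$1$.  By (F1), $\mathcal N\le\exp\{-4k^2\sigma(s)+Ck^{3/2}\}$.  There are at
most $C^k$ boundary values modulo constants.  Thus the sum of
$\exp\{4k^2\sigma(s^k(0))\}$ over all height functions on $B_k(0)$ modulo
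constants is at most $e^{Ck^{3/2}}$.

Now $\sum_y\sigma(s^k(y))$ is the average, over the cosets of $2k\Z^2$, of
$4k^2$ times the sum over one coset.  By Jensen's inequality it suffices to
treat one coset.  Since $\sigma\le0$, we may drop the boxes not contained in
$Q$.  The remaining ones cover all but $O(kn)$ edges, and we multiply the
bounds for these boxes.  On the torus there are in addition $O(N)$ choices of
the additive constant.
\end{proof}

\begin{lem}\label{lem:lower}
Let $\phi:\R^2\to\R$ satisfy $|D^2\phi|\le C/r$, and let $\nabla\phi$ stay in
$\cT$ at distance at least $c\ell^{-1/6}$ from $\partial\cT$.  Take boxes of
radius $\ell$ at mutual distances at least $C_1\ell^{5/6}$, with $C_1$ large,
such that every point is within $O(\ell)$ of one of them.  Then each box $B$
carries a family of at least
$\exp\{-\int_B\sigma(\nabla\phi)-C\ell^{3/2}\}$ height functions, such that
any choice of one member from each family extends to a height function on
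$\Z^2$ within $O(\ell)$ of $\phi$.
\end{lem}

\begin{proof}
Let $s$ be the value of $\nabla\phi$ at the center of $B$.  By subadditivity,
the marginal of $\pi_s$ on $B$ has entropy at least $-4\ell^2\sigma(s)-C\ell$.
By (F2), at least $\exp\{-4\ell^2\sigma(s)-C\ell\}$ height functions on $B$ are
therefore within $C\ell^{2/3}$ of $\phi$.  These form our family.  If $x$ and
$y$ lie in different boxes, then
$$
h(x)-h(y)\le d(x-y)-c\ell^{-1/6}|x-y|+C\ell^{2/3}\le d(x-y),
$$
and we take the maximal extension given by (F3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Apply Lemma \ref{lem:lower} to $\phi(x)=\rho^N\cdot x+N\psi_0(x/N)$ with
$\gamma<1-\delta'$ small, making all choices periodically, so that the maximal
extension is in $\Omega_N$.  The boxes can be arranged to cover all but a
fraction $O(\ell^{-1/6})$ of the torus.  Hence the set in the corollary has at
least $\exp\{-N^2F(\psi_0)-CN^2\ell^{-1/6}\}$ elements, which gives
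\eqref{eq:ini}.  The last assertion follows from Theorem \ref{thm:main} and
Markov's inequality.
\end{proof}

\subsection{Flatness on mesoscopic boxes}

\begin{prop}\label{prop:flat}
Let $Q=B_{2R}(0)$.  Under $\mu_Q$, the expected number of bad sites
$y\in B_R(0)$ with $s(y)\in\cK$ is at most $C\e R^2$.
\end{prop}

\begin{proof}
{\it Step 1}.  Let $\mathcal N$ be the cardinality of the support of $\mu_Q$.
We claim that, for every $h$ in this support,
\begin{equation}\label{eq:lower}
\log\mathcal N\ge-\sum_{y\in Q\cap\Z^2}\sigma(s^r(y))-CR^2\ell^{-1/24}.
\end{equation}
Let $\phi_0(x)$ be the mean of $h$ over $B_r(x)$, so that $\nabla\phi_0=s^r$
and $|D^2\phi_0|\le C/r$.  Put $\eta=\ell^{-1/6}$ and
$\phi=(1-\eta)\phi_0+\eta\{h(0)+(x_1+x_2)/3\}$.  Apply Lemma \ref{lem:lower} to
$\phi$, with boxes covering all but a fraction $O(\eta)$ of the plane.  Let
$h_{\min},h_{\max}$ be the extremal extensions of $h|_{\partial Q}$, and
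replace each function given by the lemma by its median with $h_{\min}$ and
$h_{\max}$.  The result has the correct boundary values.  A box contained in
$Q$ is not affected unless it lies in
$$
E=\{x\in Q;\ \phi_0(x)\ge h_{\max}(x)-C\eta R\ \text{ or }\
\phi_0(x)\le h_{\min}(x)+C\eta R\}.
$$
Since $\sigma$ is $\frac12$-H\"older, \eqref{eq:lower} follows once we show that
$\int_E|\sigma(\nabla\phi_0)|\le C\eta^{1/4}R^2$.

We consider the first alternative in $E$, the second being symmetric, and we
may discard the points within $\sqrt\eta R$ of $\partial Q$.  For each
remaining $x$ there is $y\in\partial Q$ with
$\phi_0(x)-\phi_0(y)\ge d(x-y)-C\eta R$.  The vector $x-y$ is a non-negative
combination of two adjacent lattice directions, and $d$ is linear on the cone
they span.  One of them, say $b$, has a coefficient at least $t=c\sqrt\eta R$.
Therefore the non-negative function $d(b)-b\cdot\nabla\phi_0$ has integral at
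most $C\eta R$ along the segment $[x-tb,x]$.  On each line parallel to $b$, the
points $x\in Q$ with this property are covered by $O(\eta^{-1/2})$ such
segments.  The integral of $d(b)-b\cdot\nabla\phi_0$ over all of these points
is thus $O(\sqrt\eta R^2)$.  We conclude by Schwarz's inequality, because
$|\sigma(s)|^2\le C\min_is_i\le C(d(b)-b\cdot s)$ for each of the six
directions $b$.

\noindent
{\it Step 2}.  Lemma \ref{lem:upper} and Jensen's inequality give
$\log\mathcal N+\mu_Q[\sum_y\sigma(s^\ell(y))]\le CR^2\ell^{-1/2}$.  Let
$\bar s(y)=s^r(y)+O(1/\ell)$ be the average of $s^\ell$ over the sites of
$B_r(y)$, and let $\Gamma(y)\ge0$ be the average of $\sigma(s^\ell)$ over these
sites minus $\sigma(\bar s(y))$.  Combining with \eqref{eq:lower}, we obtain
$$
\mu_Q\Big[\sum_{y\in Q\cap\Z^2}\Gamma(y)\Big]\le CR^2\ell^{-1/24}=C\e^5R^2.
$$
If $s(y)\in\cK$, then \eqref{eq:convex} bounds the mean square of
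$s^\ell-s(y)$ on $B_r(y)$ by $C(\Gamma(y)+\ell^{-2})$.  Now $s^\ell$ is the
gradient of a Lipschitz function within $O(\ell)$ of $h$.  By Poincar\'e's
inequality and the Lipschitz bound, the oscillation of $h(x)-s(y)\cdot x$ on
$B_r(y)$ is at most $Cr(\Gamma(y)+\ell^{-2})^{1/4}$.  Hence $y$ is good unless
$\Gamma(y)\ge c\e^4$, and Markov's inequality ends the proof.
\end{proof}

\section{Summation by parts and local averages}

\subsection{Runs and flows}

A \emph{column} is a lattice line parallel to $e$.  Set
$$
h^+(x)=\min_{i=1,2}h(x+e_i),\quad h^-(x)=\max_{i=1,2}h(x-e_i),\quad
\chi_+=h^+-h,\quad\chi_-=h-h^-.
$$
The functions $h^\pm$ are height functions, and their values on a column depend
only on the two neighboring columns.  We have $\chi_\pm\ge0$ and
$\chi_++\chi_-\le1$, and we call $x$ \emph{free} if $\chi_+(x)+\chi_-(x)=1$.
Directly from the definitions,
\begin{gather}
\chi_+(x)-\chi_-(x+e)=-\nabla_1\nabla_2h(x),\label{eq:wilson}\\
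\chi_+(x)\chi_-(x+e)=\nabla_1h(x-e_1)\nabla_2h(x)
=\nabla_1h(x+e_2)\nabla_2h(x)=0.\label{eq:excl}
\end{gather}
The linear identity \eqref{eq:wilson} is the one behind \cite{LRS}, \cite{W}
and \cite{LT}.  Since $h^+(x-e)\le h^-(x)$ for all $x$, we also have
\begin{equation}\label{eq:free}
\nabla_eh^+(x-e)=\nabla_eh^-(x)=1\quad\text{if $x$ is free}.
\end{equation}

A \emph{run} is a maximal sequence of free sites $z_1,\dots,z_L$ with
$z_j=z_0+je$.  On $\T_N$ we have $L<N$, by \eqref{eq:free} and
$\rho_1+\rho_2<1$.  Given the other columns, the only remaining constraint is
$\nabla_eh\le1$ inside each run.  Thus a run has $L+1$ possible states
$k\in\{0,\dots,L\}$, which can be chosen independently for different runs of
the column: $\chi_-(z_j)=1$ for $j\le k$, and $\chi_+(z_j)=1$ for $j>k$.  The
run meets $\Add(h)$ only at $z_{k+1}$, if $k<L$, and $\Rem(h)$ only at $z_k$,
if $k>0$.  By \eqref{eq:free}, $h(z_{L+1})-h(z_0)=L$, that is,
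\begin{equation}\label{eq:bead}
\nabla_eh=0\text{ on exactly one of the $L+1$ edges from $z_0$ to $z_{L+1}$}.
\end{equation}

We define the following functions, which vanish at sites that are not free:
\begin{gather*}
\La(z_j)=L,\qquad w(z_j)=j(L+1-j),\qquad W=w1_{\Add(h)},\\
V(z_j)=j1_{\{j\le k\}},\qquad V'(z_j)=(L+1-j)1_{\{j>k\}}.
\end{gather*}
We have $V,V'\le\La$.  The sum of $W$ over a run is at most $L^2$, and that of
$V+V'$ is at least $L^2/4$.  If $k$ is uniformly distributed, the sums of $V$,
$V'$ and $W$ over the run all have mean $L(L+2)/6$.  The quantity $V'(x)$ is
the rate at which $h(x)$ increases in the growth process of \cite{BF},
\cite{T}.  Chhita and Ferrari \cite{CF} proved that
\begin{equation}\label{eq:CF}
\pi_s[V'(0)]=v(s):=\frac{\sin\pi s_1\,\sin\pi s_2}{\pi\sin\pi s_3},
\quad s\in\cT^\circ.
\end{equation}

A \emph{flow} is a function $\om(h,x)$ which does not depend on the values of
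$h$ on the column of $x$.  Its divergence is
$\dv\om=\sum_{x\in\Add(h)}\om(h,x)-\sum_{x\in\Rem(h)}\om(h,x)$.  If $\fa(h,x)$
does not depend on the column of $x$ either, then
$$
\om_\fa(z_j)=j\sum_{i=j}^L\fa(z_i),\qquad
\om'_\fa(z_j)=(L+1-j)\sum_{i=1}^j\fa(z_i)
$$
are flows.  Each is equal to $w$ times an average of $\fa$ over a part of the
run.

\begin{lem}\label{lem:div}
If $\fa$ is periodic (with sums over $\T_N$) or finitely supported, then
\begin{equation}\label{eq:div}
\begin{aligned}
\dv\om_\fa&=-\sum_x\big\{\fa(x)\nabla_1\nabla_2h(x)+V(x)\nabla_e\fa(x-e)\big\},\\
\dv\om'_\fa&=-\sum_x\big\{\fa(x+e)\nabla_1\nabla_2h(x)+V'(x)\nabla_e\fa(x)\big\}.
\end{aligned}
\end{equation}
If $\Phi$ is deterministic and $h-\Phi$ is periodic, then
\begin{equation}\label{eq:div2}
\begin{aligned}
\dv\om_{h^+-\Phi}&=\sum_x\big\{\chi_+-\nabla_1\Phi(x-e_1)\nabla_2h
-(1-\nabla_e\Phi(x-e))V\big\},\\
\dv\om'_{h^--\Phi}&=\sum_x\big\{\chi_+-\nabla_1\Phi(x+e_2)\nabla_2h
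-(1-\nabla_e\Phi(x))V'\big\}.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Write $\fa_i=\fa(z_i)$.  A run contributes to $\dv\om_\fa$ the amount
$$
\sum_{i>k}\fa_i-k\fa_k=\Big\{\sum_{i>k}\fa_i-\sum_{i\le k}\fa_{i-1}\Big\}
-\sum_{i\le k}i(\fa_i-\fa_{i-1}).
$$
The terms in braces add up to $\sum_x\fa(x)(\chi_+(x)-\chi_-(x+e))$, and we use
\eqref{eq:wilson}.  Likewise, the contribution to $\dv\om'_\fa$ is
$$
(L-k)\fa_{k+1}-\sum_{i\le k}\fa_i
=\Big\{\sum_{i>k}\fa_{i+1}-\sum_{i\le k}\fa_i\Big\}
-\sum_{i>k}(L+1-i)(\fa_{i+1}-\fa_i).
$$
For \eqref{eq:div2}, use \eqref{eq:free} in the terms containing $V$ and $V'$.
In the other terms, write $h^\pm-\Phi=(h-\Phi)\pm\chi_\pm$, sum by parts in the
direction $e_1$ in the part with $h-\Phi$, and use \eqref{eq:wilson} and
\eqref{eq:excl}.  Note that $\sum\chi_-=\sum\chi_+$ by \eqref{eq:wilson}.
\end{proof}

Taking $\fa\equiv1$ on $\T_N$, we see that
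\begin{equation}\label{eq:A}
A(h):=\sum_{x\in\Add(h)}w(x)=\sum_{x\in\Rem(h)}w(x)
\ge\frac12\,\sharp\{\text{free sites}\}.
\end{equation}

\subsection{Equivalence of ensembles with a polynomial error}

Fix a smooth even bump function and rescale it to a probability kernel $\theta$
on $\Z^2$ supported in $B_{r/40}(0)$.  Let $\vartheta$ be the uniform
probability kernel on the sites of $B_R(0)$.  By \eqref{eq:bead}, if $y$ is
good, then every run meeting $B_{r/2}(y)$ has length at most $C_2\e r$.  For
$X\in\{V,V',W,\chi_+\}$, we set
$$
\Xi_X(y)=1_{\{y\text{ is good}\}}\big\{\theta*X(y)-X^\circ(s(y))\big\},
$$
where $V^\circ=(V')^\circ=W^\circ=v$ and $\chi_+^\circ(s)=s_1s_2+s_3v(s)$.
This is a function of $h$ on $B_r(y)$, bounded by $Cr$.

\begin{lem}\label{lem:mean}
With $B=B_r(0)$, we have $|\mu_B[\Xi_X(0)]|\le C\sqrt\e$.
\end{lem}

\begin{proof}
We may assume that $s=s(0)\in\cK$ and that $h(x)-s\cdot x$ oscillates by at
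most $\e r$ on $\partial B$, since otherwise $\Xi_X(0)=0$.  Comparison with
$\pi_s$, by (F2) and (F3), shows that the site $0$ is good outside an event of
probability $Ce^{-cr^{1/3}}$.  Events of such probability are negligible in
what follows.  Thus $|h-\bar h|\le C\e r$ on $B$, for a deterministic affine
function $\bar h$ of slope $s$.

\noindent
{\it Step 1}.  Let $Uh(x)$ be the mean of $h(x)$ after the column of $x$ is
resampled uniformly inside $B$.  On a run in the interior of $B$, we have
$2(Uh-h)(z_j)=1-2j/(L+1)+\chi_+(z_j)-\chi_-(z_j)$.  Summing by parts and using
\eqref{eq:wilson}, we get
\begin{equation}\label{eq:heat}
2\sum\Theta\,(Uh-h)=-\sum\Theta\,\nabla_1\nabla_2h-\sum X_0\nabla_e\Theta,
\end{equation}
provided that the runs meeting the support of $\Theta$ are interior.  Here
$X_0(x)\ge0$ is $\chi_-(x+e)$, plus $j(L-j)/(L+1)$ if $x$ is the $j$th site of
a run of length $L$.  A run contributes $k+L(L-1)/6$ to $\sum X_0$, and this
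has mean $L(L+2)/6$.  Hence $\pi_s[X_0(0)]=v(s)$ by \eqref{eq:CF}.

\noindent
{\it Step 2}.  Let $\tilde\theta$ be any kernel like $\theta$, with support in
$B_{r/20}(0)$.  We show that
\begin{equation}\label{eq:X0}
\mu_B\Big[\sum\tilde\theta X_0\Big]=v(s)+O(\sqrt\e).
\end{equation}
Let $h'$ have the law $\pi_{s'}$ with $s'=s+\sqrt\e\,e$, normalized so that it
is within $C\e r$ of $\bar h(x)+\sqrt\e(x_1+x_2-r/4)$ on $B$, except on a
negligible event.  By (F3), the resampling of a column can be realized by a
random increasing map, by drawing its sites one after another.  Given the
boundary values, apply the same maps to $h$ and $h'$, at rate one for each
column, and couple $h$ and $h'$ by a stationary law of this finite Markov
chain.  The marginals are correct by (F4).

Let $g=h\vee h'$.  The image of $g$ under an increasing map dominates the
maximum of the images of $h$ and $h'$.  Stationarity therefore gives
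$E[Ug(x)-g(x)]\ge0$ at every interior site $x$.  Apply \eqref{eq:heat} to $g$,
with
$$
\Theta(x)=\sum_{j=1}^{n}\tilde\theta(x-je)\ge0,\quad n=[r/4],\qquad
\nabla_e\Theta=\tilde\theta-\tilde\theta(\cdot-ne).
$$
Since $|g-\bar h|\le C\sqrt\e r$, the runs of $g$ have length $O(\sqrt\e r)$.
Since $\nabla_1\nabla_2\Theta=O(r^{-3})$, we have
$\sum\Theta\nabla_1\nabla_2g=O(\sqrt\e)$.  Moreover, $g=h$ where
$x_1+x_2\le r/5$ and $g=h'$ where $x_1+x_2\ge3r/10$.  We conclude that
$$
0\le C\sqrt\e-\mu_B\Big[\sum\tilde\theta X_0\Big]+v(s').
$$
This is the upper bound in \eqref{eq:X0}.  For the lower bound, replace
$\sqrt\e$ by $-\sqrt\e$ in the definition of $h'$, and take $g=h\wedge h'$.

\noindent
{\it Step 3}.  Choose $\tilde\theta\ge cr^{-2}$ on $B_{r/30}(0)$.  Then
\eqref{eq:X0} shows that the sum of $L^2$ over the runs meeting $B_{r/35}(0)$
has mean $O(r^2)$.  Along each of these runs $\theta$ varies by $O(\e r^{-2})$,
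and the sums of $X_0,V,V',W$ over the run have the same conditional mean given
the other columns.  Hence \eqref{eq:X0} with $\tilde\theta=\theta$ proves the
lemma for $V$, $V'$ and $W$.

Finally, let $\fa=\theta(h^+-\bar h)$.  For an interior site $x$, the map
$h\mapsto h+1_x$ is a bijection from $\{x\in\Add(h)\}$ to $\{x\in\Rem(h)\}$
which preserves $\om_\fa(h,x)$.  Thus $\mu_B[\dv\om_\fa]$ is negligible.  The
computation which gave \eqref{eq:div2}, with
$|\nabla\theta|\,|h-\bar h|\le C\e r^{-2}$, then yields
$\mu_B[\sum\theta(\chi_+-s_1\nabla_2h-s_3V)]=O(\e)$.  Since
$\sum\theta\nabla_2h=s_2+O(\e)$, the lemma follows for $\chi_+$.
\end{proof}

\begin{prop}\label{prop:equiv}
The function
$$
\Upsilon(y)=\vartheta*1_{\{\text{\rm bad},\,s\in\cK\}}(y)
+\sum_{X}\big\{|\vartheta*\Xi_X(y)|+|\vartheta*\Xi_X(y)|^2\big\}
$$
depends only on $h$ in $Q=B_{2R}(y)$, is bounded by $Cr^2$, and satisfies
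$\mu_Q[\Upsilon(y)]\le C\sqrt\e$.
\end{prop}

\begin{proof}
The first term is treated by Proposition \ref{prop:flat}.  For the others,
split the sites $z\in B_R(y)$ into cosets of $2r\Z^2$.  Within one coset, the
variables $\Xi_X(z)$ are independent given $h$ on the boundaries of the boxes
$B_r(z)$, and their conditional means are $O(\sqrt\e)$ by Lemma
\ref{lem:mean}.  Therefore
$\mu_Q[|\vartheta*\Xi_X(y)|^2]\le C\e+Cr^2(r/R)^2\le C\e$.
\end{proof}

\section{Conservative flows}

This section is deterministic.  We fix $t\in[0,T]$, and all estimates are
uniform in $t$.  Put
$$
p=\rho+\nabla\psi,\qquad m=-\dv\nabla\sigma(p),\qquad M=m/N,\qquad
u=\tilde h-\psi,
$$
so that $\partial_t\psi=\Delta m$.  When written without an argument, $v$ and
$Dv$ denote the function \eqref{eq:CF} and its gradient, evaluated at $p$.  With
subscripts for derivatives in $s$, one checks that $v\sigma_{11}=v_1$,
$v\sigma_{22}=v_2$ and $2v\sigma_{12}=v_1+v_2-1$.  Hence
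\begin{equation}\label{eq:burgers}
mv=\partial_1\partial_2\psi-\partial_ev.
\end{equation}
This holds for every profile; compare the divergence form of the equation in
\cite{LT}.  Linearize \eqref{eq:burgers} in $\psi$ and integrate against
$\partial_t\psi/v$.  Since the linearization of $\psi\mapsto m$ is a symmetric
operator, we obtain
\begin{equation}\label{eq:adjoint}
\partial_1\partial_2\fa-\dv\big\{(\partial_e\fa-m\fa)Dv\big\}=\partial_tm
\quad\text{for }\fa=\partial_t\psi/v.
\end{equation}

\subsection{Regular configurations}

Let $\Omega=\{h\in\Omega_N;|\lan\tilde h-\psi_0\ran|\le N^{-\delta}\}$.  This is
a finite set, invariant under the dynamics.  We define
\begin{gather*}
Y=\lan|s-p|^2\ran,\qquad\cE_0=\e+\lan\Upsilon\ran,\qquad\cE=Y+\cE_0,\\
\beta=\theta*1_{\{\text{bad}\}},\qquad Z=\lan\beta\La\ran,\qquad
K=\sqrt{\log N},\qquad a=K^{-4}.
\end{gather*}
The quantity $Y$ will be controlled by the entropy, and $\cE_0$ by local
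equilibrium.  The difficulty lies in $Z$.  Errors of size $R^3/N$ are absorbed
in $\e$ without comment.  We have $\lan\beta\ran\le C\cE$.  Since the mean of
$\psi$ is conserved, Poincar\'e's inequality and the Lipschitz bound give
\begin{equation}\label{eq:poincare}
\|u\|_\infty^4+\lan u^2\ran\le C(Y+\e).
\end{equation}
For a smooth vector field $\mathbf F$ on $\T^2$, summation by parts gives
\begin{equation}\label{eq:parts}
\lan\mathbf F\cdot(s-p)\ran=-\lan u\dv\mathbf F\ran+O(r/N).
\end{equation}

We call $h\in\Omega$ \emph{regular} if $Y\le a^4$ and $h$ has at least $c_0N^2$
free sites, where $c_0>0$ is fixed in Lemma \ref{lem:Psi}.  Let $\cB=\cB_t$ be
the set of the other elements of $\Omega$, and let $\cG$ be the set of all
$h-1_x$ with $h$ regular and $x\in\Rem(h)$.  For configurations which are
regular or in $\cG$, we have by \eqref{eq:poincare}, \eqref{eq:bead} and
\eqref{eq:A} that
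\begin{equation}\label{eq:reg}
\|u\|_\infty\le Ca,\qquad\La\le CaN,\qquad A\ge cN^2.
\end{equation}

For $J$ on $\T_N$, let $\|J\|_*$ be the supremum of $\lan J\phi\ran$ over all
$\phi$ with $\lan\phi^2\ran+\sum_{x\sim y}(\phi(x)-\phi(y))^2\le1$.  By the
two-dimensional discrete Sobolev inequality, such $\phi$ satisfy
$\|\phi\|_\infty\le CK$.  Hence
\begin{equation}\label{eq:norm}
\|J\|_*\le\lan J^2\ran^{1/2},\qquad\|J\|_*\le CK\lan|J|\ran.
\end{equation}

\begin{lem}\label{lem:expand}
We have $\lan\La\ran\le Z+r$ and
\begin{equation}\label{eq:Z}
\lan\beta W\ran\le C(Z+\sqrt{\e\cE}),\qquad Z\le C\lan\beta(V+V')\ran+C\cE.
\end{equation}
If $|\fa|\le Cb$ with $b\le1$, and the discrete gradient of $\fa$ is $O(1/N)$,
then, for $X\in\{V,V',W,\chi_+\}$,
\begin{gather}
\lan\fa(1-\beta)X\ran=\big\lan\fa\{X^\circ(p)+DX^\circ(p)\cdot(s-p)\}\big\ran
+O(\cE),\label{eq:expand}\\
\|\fa(W-v)\|_*\le C(\sqrt\cE+bKZ).\label{eq:Wnorm}
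\end{gather}
\end{lem}

\begin{proof}
Call a run \emph{long} if $L>C_2\e r$.  We have $\beta=1$ on long runs, which
gives the first bound.  On any other run, $\beta$ varies by $O(\e)$.  Since
$\lan(1-\beta)X\ran=\lan1_{\{\text{good}\}}\theta*X\ran\le C+\sqrt\cE$, we get
$\lan\La\ran\le4\lan V+V'\ran\le C(1+Z+\sqrt\cE)$.  Comparing the sums over
each run, we find $\lan\beta W\ran\le Z+C\e\lan\La\ran$ and
$Z\le4\lan\beta(V+V')\ran+C\e\lan\La\ran$.  As $\cE\ge\e$, this proves
\eqref{eq:Z}.

Next, let $\phi$ satisfy $\lan|\nabla\phi|\ran\le C/N$.  Since $X\le r^2$
wherever $\beta<1$, commuting $\phi$ with the two convolutions gives
$$
\lan\phi(1-\beta)X\ran=\lan1_{\{\text{good}\}}\theta*(\phi X)\ran
=\lan\phi1_{\{\text{good}\}}X^\circ(s)\ran+\lan\phi\,\vartheta*\Xi_X\ran
+O(Rr^2/N).
$$
With $\phi=\fa$, Taylor's formula gives \eqref{eq:expand}.  Taking for $\phi$
the product of $\fa$ and a test function for $\|\cdot\|_*$, we get
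$\|\fa\{(1-\beta)W-v\}\|_*\le C\sqrt\cE$ by Schwarz's inequality.  The
remaining part $\fa\beta W$ is estimated by \eqref{eq:norm} and \eqref{eq:Z}.
\end{proof}

\begin{lem}\label{lem:flip}
For $x\in\Rem(h)$, let $L_x$ be one plus the largest length of a run of $h$
which contains $x$ or has an endpoint in $B_3(x)$.  When $h$ is replaced by
$h-1_x$, the quantity $A$ changes by $O(L_x)$, $Z$ by $O((r^3+L_x)/N^2)$, and
$Y,\cE_0$ by $O(1/N)$.  If $h$ is regular, then
\begin{equation}\label{eq:cube}
\sum_{x\in\Rem(h)}w(x)L_x\le CN^2(r^3+aNZ).
\end{equation}
\end{lem}

\begin{proof}
The run of $x$ changes its state by one.  Only the sites $x\pm e_i$ can become
free or cease to be free.  The heights in their columns do not change, so
\eqref{eq:bead} shows that runs can neither merge nor split.  Thus a bounded
number of runs, possibly empty ones, gain or lose a bounded number of sites at
their ends.  Consequently $A$ changes by $O(L_x)$, and $\La$ changes by
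$O(L_x)$ in $\ell^1$ norm.  The function $\beta$ changes at $O(r^2)$ sites, and
it equals $1$ on long runs both before and after.  This gives the bound for
$Z$.  Both $Y$ and $\cE_0-\e$ are averages of functions of range $O(R)$ bounded
by $Cr^2$.  Finally, $w(x)\le L_x^2$, and each run enters the definition of
$L_x$ for a bounded number of $x\in\Rem(h)$.  By \eqref{eq:reg}, the sum of
$L^3$ over long runs is at most $CaN\cdot N^2Z$, whence \eqref{eq:cube}.
\end{proof}

\subsection{Two flows with zero total flux}

We make two choices of a function $\fa$, a size $b$, a flow $\om$ and a cutoff
$\kappa$:
\begin{align*}
\fa_1&=\partial_t\psi/v,&b_1&=1,&\om_1&=\om_{\fa_1},
&\kappa_1&=\frac1{1+Z},\\
\fa_2&=u,&b_2&=a,&\om_2&=\tfrac12\big(\om_{u+\chi_+/N}+\om'_{u-\chi_-/N}\big),
&\kappa_2&=\frac{1+K^2Z}{(1+Z)^2}.
\end{align*}
Note that $\om_2$ is a flow, because $u\pm\chi_\pm/N=(h^\pm-\Phi)/N$ with
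$\Phi(x)=\rho^N\cdot x+N\psi(t,x/N)$.  For $i=1,2$ and $\zeta\in\cG$, we set
$$
J_i(\zeta,x)=\kappa_i\,e^{M(x)}(\om_i-\la_iw)1_{\Add(\zeta)}(x),\qquad
\la_i=\frac{\sum_{\Add(\zeta)}e^M\om_i}{\sum_{\Add(\zeta)}e^Mw},
$$
where everything is evaluated at $\zeta$.  We put $J_i=0$ for
$\zeta\notin\cG$.  Then $\lan J_i\ran=0$, so that $J_i$ only moves cubes from
one site to another, and $\lan|J_i|\ran\le r^2$.  For $h\in\Omega$, let
$$
\Gamma_i(h)=\frac1N\sum_{x\in\Rem(h)}e^{-M(x)}J_i(h-1_x,x),\qquad
Z_*=\kappa_2Z,\qquad\cE_*=Y+K^4\cE_0.
$$

\begin{prop}\label{prop:flows}
For regular $h$ and $x\in\Rem(h)$, with the right hand sides evaluated at $h$,
\begin{gather}
|\Gamma_1(h)-\lan u\,\partial_tm\ran|
+\|J_1(h-1_x,\cdot)-\partial_t\psi\|_*^2\le C(\cE_*+Z_*),\label{eq:flow1}\\
\Gamma_2(h)\ge cZ_*-C\cE_*,\qquad
\|J_2(h-1_x,\cdot)\|_*^2\le C(\cE_*+K^{-4}Z_*).\label{eq:flow2}
\end{gather}
\end{prop}

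\begin{proof}
We omit the index $i$ when both cases are treated together.

\noindent
{\it Step 1: the norms}.  Consider a configuration which is regular or in
$\cG$.  On a run of length $L$ we have $|\om-\fa w|\le Cw\min(b,L/N)$, and
therefore
\begin{equation}\label{eq:omphi}
\lan|\om1_{\Add}-\fa W|\ran+\lan|e^M\om1_{\Add}-\fa W|\ran\le C(bZ+r^3/N).
\end{equation}
In both cases $|\lan\fa v\ran|\le C\sqrt\cE$, by $\int\partial_t\psi=0$ and
\eqref{eq:poincare}.  From $|\om|\le Cbw$, $A\ge cN^2$ and Lemma
\ref{lem:expand}, we obtain
\begin{equation}\label{eq:lambda}
|\la|\le C\min(b,\sqrt\cE+bZ).
\end{equation}
Together with \eqref{eq:norm} and \eqref{eq:Wnorm}, the latter used for $\fa$
and for the function $e^M$, this shows that
\begin{equation}\label{eq:Jnorm}
\|J-\kappa\fa v\|_*\le C\kappa(\sqrt\cE+bKZ)\quad\text{on }\cG.
\end{equation}
The cutoffs satisfy
$$
\frac{Z}{1+Z}\le Z_*,\qquad\frac{K^2Z^2}{(1+Z)^2}\le Z_*\le K^2,\qquad
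\kappa_2\le K^2,\qquad\kappa_2^2\le2+2K^2Z_*.
$$
Since $Y\le a^4$ for regular $h$, it follows that
\begin{equation}\label{eq:kappa}
(1+\kappa_2+\kappa_2^2)\cE\le C(\cE_*+K^{-4}Z_*),\qquad
(\kappa_2aKZ)^2\le K^{-4}Z_*.
\end{equation}
By Lemma \ref{lem:flip}, $\cE$ and $Z$ differ by $O(1/N)$ at $h$ and $h-1_x$.
Hence \eqref{eq:Jnorm} gives the two bounds on the norms.

\noindent
{\it Step 2: freezing $\kappa$ and $\la$}.  The values $\om(x)$ and $w(x)$ are
the same for $h$ and $h-1_x$.  As in Lemma \ref{lem:flip}, the numerator and
the denominator of $\la$ change by $O(L_x)$, so that $\la$ changes by
$O(L_x/N^2)$.  Moreover, $\kappa+|d\kappa/dZ|\le CK^2/(1+Z)$.  If we evaluate
$\kappa$ and $\la$ at $h$ instead of $h-1_x$ in the definition of $\Gamma$, the
error is thus, by \eqref{eq:cube}, at most
$$
\frac{CK^2}{N^3(1+Z)}\sum_{x\in\Rem(h)}w(x)(r^3+L_x)
\le C\e+\frac{CK^2aZ}{1+Z}\le C(\e+K^{-2}Z_*).
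$$
By \eqref{eq:A} and the definition of $\la$,
$$
\frac1N\sum_{\Rem(h)}(\om-\la w)
=-\frac1N\dv\om-\frac1N\sum_{\Add(h)}(e^M-1)(\om-\la w).
$$
We have $\int mv=0$ by \eqref{eq:burgers}.  Hence
$|\lan mW\ran|\le C(\sqrt Y+\cE+Z)$ by Lemma \ref{lem:expand}, and
$|\la\lan mW\ran|\le C(\cE+bZ)$ by \eqref{eq:lambda}.  Using
\eqref{eq:omphi} and Lemma \ref{lem:expand} once more, we arrive at
\begin{equation}\label{eq:Gamma}
\begin{gathered}
\Gamma=\kappa\{I+O(\cE+bZ)\}+O(\e+K^{-2}Z_*),\\
I:=-\frac1N\dv\om-\big\lan m\fa\{v+Dv\cdot(s-p)\}\big\ran.
\end{gathered}
\end{equation}

\noindent
{\it Step 3: the first flow}.  By \eqref{eq:div} and \eqref{eq:expand}, with
$\fa=\fa_1$,
\begin{align*}
I_1={}&\big\lan\fa\,\partial_1\partial_2\psi+(\partial_e\fa-m\fa)v\big\ran\\
&+\big\lan u\,\partial_1\partial_2\fa+(\partial_e\fa-m\fa)Dv\cdot(s-p)\big\ran
+O(\cE+Z).
\end{align*}
The first term is $O(1/N)$ by \eqref{eq:burgers}.  The second is
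$\lan u\,\partial_tm\ran+O(r/N)$ by \eqref{eq:parts} and \eqref{eq:adjoint}.
Since $1-\kappa_1=\kappa_1Z\le Z_*$, this proves \eqref{eq:flow1}.

\noindent
{\it Step 4: the second flow}.  By \eqref{eq:div2},
$$
-\frac1N\dv\om_2=\Big\lan p_3\frac{V+V'}2-\chi_++p_1s_2\Big\ran+O(\e+Z/N).
$$
Split $V$, $V'$ and $\chi_+$ by means of $1=\beta+(1-\beta)$.  The part with
$\beta$ is at least $cZ-C\cE$, by \eqref{eq:Z} and $p_3\ge c$.  By
\eqref{eq:expand}, the rest is, up to $O(\cE)$, the average of the
linearization at $s=p$ of
$$
p_3v(s)-\chi_+^\circ(s)+p_1s_2=e\cdot(s-p)\,v(s)-(s_1-p_1)s_2.
$$
By \eqref{eq:parts} and \eqref{eq:burgers}, this average equals
$\lan u(\partial_1p_2-\partial_ev)\ran=\lan umv\ran$ up to $O(r/N)$.  It
cancels the term $\lan m\fa_2v\ran$ in $I_2$, while
$\lan mu\,Dv\cdot(s-p)\ran=O(\cE)$ by \eqref{eq:poincare}.  Thus
$I_2\ge cZ-C\cE$.  Since $b_2=a\to0$, \eqref{eq:Gamma} and \eqref{eq:kappa}
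give the first inequality in \eqref{eq:flow2}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{The density of walking cubes}

In this and the next subsection, $t$ is fixed and $f$ is a positive function on
$\Omega$ of total mass at most $1$.  We write $E_f$ for the sum against $f$.
For each $\zeta$ obtained by removing a cube from an element of $\Omega$, let
$n_\zeta$ be the function on $\T_N$ determined by
$$
n_\zeta(x)=f(\zeta+1_x)\ \text{ for }x\in\Add(\zeta),\qquad
\Delta_1n_\zeta(x)=0\ \text{ otherwise}.
$$
By \eqref{eq:gen}, $L_Nf(h)=\sum_{x\in\Rem(h)}\Delta_1n_{h-1_x}(x)$.  We put
$$
g_\zeta=e^{-M}n_\zeta,\qquad q_\zeta=\lan\sqrt{g_\zeta}\ran,\qquad
\cD_\zeta=N^2\sum_{x\sim y}\big(\sqrt{g_\zeta(x)}-\sqrt{g_\zeta(y)}\big)^2,
$$
where the sum is over unoriented edges.  We also put
$\cD=\sum_\zeta\cD_\zeta$ and
$$
\err=\e^{1/3}+N^{-1/2}\cD+N^4f(\cB).
$$
The measure
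$$
f^-(\zeta)=\sum_{x\in\Add(\zeta)}f(\zeta+1_x)\frac{w(x)}{A(\zeta+1_x)}
$$
is obtained from $f$ by removing one cube, chosen with probability $w/A$.  Its
mass is at most $1$.

For $\zeta\in\cG$, the weights $w(x)/A(\zeta+1_x)$ add up to $1+O(1/N)$, by
\eqref{eq:A}, \eqref{eq:reg} and Lemma \ref{lem:flip}.  The Sobolev inequality
gives $\|\sqrt{g_\zeta}-q_\zeta\|_\infty\le CK\sqrt{\cD_\zeta}/N$.  Hence
$f^-(\zeta)$ and all $f(\zeta+1_x)$ differ from $q_\zeta^2$ by at most
$CK^2(q_\zeta^2+\cD_\zeta)/N$.  This implies first that
$\sum_{\cG}q_\zeta^2\le C(1+\cD)$, and then that
\begin{equation}\label{eq:close}
\sum_{\zeta\in\cG}\Big\{|f^-(\zeta)-q_\zeta^2|
+\max_{x\in\Add(\zeta)}|f(\zeta+1_x)-q_\zeta^2|\Big\}\le\frac{CK^2}N(1+\cD).
\end{equation}

The next lemma is our one-block estimate.  Although the dynamics conserves the
volume, the local equilibria are not tilted by the volume; this comes from the
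identity \eqref{eq:A}.

\begin{lem}\label{lem:block}
$K^4E_f[\cE_0]\le C\,\err$.
\end{lem}

\begin{proof}
Let $f_Q$ and $f_Q^-$ be the marginals on $Q=B_{2R}(y)$.  For an interior site
$x$ of $Q$, \eqref{eq:close} gives
$$
\sum_{\xi:\,x\in\Add(\xi)}|f_Q(\xi+1_x)-f^-_Q(\xi)|
\le CK^2(1+\cD)/N+2f(\cB),
$$
where the last term accounts for $\zeta\notin\cG$.  The removed cube lies in
$Q$ for only $O(R^2)$ values of $y$.  Thus the average over $y$ of
$\sum_\xi|f_Q^-(\xi)-f_Q(\xi)|$ is at most $CR^2/N^2+f(\cB)$.  Apply (F4) to
$f_Q$ for each boundary condition.  On average over $y$, the total variation
distance between $f_Q$ and a mixture of measures $\mu_Q$ is at most
$CR^{C_0+2}\{K^2(1+\cD)/N+f(\cB)\}$.  The lemma follows from Proposition
\ref{prop:equiv} and the choice of $\gamma$.
\end{proof}

\subsection{Identification of the chemical potential}

For a function $J(\zeta,x)$, we write
$[J]=N\sum_\zeta\lan J(\zeta,\cdot)g_\zeta\ran$.  Let $G=N^3\Delta_1e^M$.  Then
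$\lan G\ran=0$, and $G=\partial_t\psi+O(1/N)$ by \eqref{eq:pde}.

\begin{prop}\label{prop:repl}
$\big|[G]-E_f\lan u\,\partial_tm\ran\big|\le\frac12\cD+C(E_f[Y]+\err)$.
\end{prop}

\begin{proof}
Suppose that $J$ vanishes for $\zeta\notin\cG$, and that $\lan J\ran=0$ and
$\lan|J|\ran\le Cr^2$ for each $\zeta$.  Expand
$g_\zeta=q_\zeta^2+2q_\zeta(\sqrt{g_\zeta}-q_\zeta)+(\sqrt{g_\zeta}-q_\zeta)^2$.
The first term does not contribute, and so
$$
N|\lan Jg_\zeta\ran|\le Cq_\zeta\sqrt{\cD_\zeta}\,\|J\|_*+Cr^2K^2\cD_\zeta/N.
$$
By \eqref{eq:close} and $\|J\|_*\le CKr^2$, we get for every $\eta>0$
\begin{equation}\label{eq:dual}
|[J]|\le\eta\cD+C_\eta\Big\{\sum_\zeta f^-(\zeta)\|J(\zeta,\cdot)\|_*^2
+\err\Big\}.
\end{equation}
On the other hand, $[J_i]=E_f[\Gamma_i]$ by definition.  Let $E'$ be the part
of $E_f$ carried by regular configurations.  Since $|\Gamma_i|\le CK^2N^3$, the
contributions of $\cB$ to all terms below are $O(\err)$.  By Lemma
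\ref{lem:block}, $E'[\cE_*]\le E_f[Y]+C\,\err$.

Take first $J=J_2$.  From \eqref{eq:flow2} and \eqref{eq:dual},
$$
cE'[Z_*]\le\eta\cD+C_\eta\big(E_f[Y]+\err+K^{-4}E'[Z_*]\big).
$$
For large $N$ the last term is absorbed in the left hand side, so that
\begin{equation}\label{eq:cacc}
E'[Z_*]\le C\eta\cD+C_\eta(E_f[Y]+\err).
\end{equation}
Take next $J=G1_\cG-J_1$.  If $\zeta\notin\cG$, then every $\zeta+1_x$ is in
$\cB$.  Hence $|[G]-[G1_\cG]|\le CN^3f(\cB)$ by the maximum principle for
$n_\zeta$.  From \eqref{eq:flow1}, and \eqref{eq:dual} with $\eta=1/4$,
$$
\big|[G]-E_f\lan u\,\partial_tm\ran\big|
\le\tfrac14\cD+C(E_f[Y]+E'[Z_*]+\err).
$$
It remains to insert \eqref{eq:cacc} with a sufficiently small $\eta$.
\end{proof}

\subsection{Relative entropy}

Our reference measure on $\Omega$, which is not normalized, is
$$
\Psi_t(h)=\exp\big\{N^2\big(\lan mu\ran+F(\psi(t,\cdot))\big)\big\}.
$$

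\begin{lem}\label{lem:Psi}
If $c_0>0$ is small enough, then, for some $c_1>0$,
$$
\sum_{h\in\Omega}\Psi_t(h)e^{c_1N^2Y}\le e^{C\e N^2},\qquad
\Psi_t(\cB_t)\le e^{-c_1a^4N^2/2}.
$$
\end{lem}

\begin{proof}
By \eqref{eq:convex} and \eqref{eq:parts},
$\lan\sigma(s)\ran\ge F(\psi)+\lan mu\ran+c_1Y-Cr/N$.  The first bound is
therefore a consequence of Lemma \ref{lem:upper}, and it controls the part
$\{Y>a^4\}$ of $\cB_t$.  On the remaining part, we have
$\Psi_t\le e^{N^2(F(\psi)+Ca)}$, and $\max_tF(\psi(t,\cdot))<0$.  By
\eqref{eq:wilson}, $h$ is determined by $\chi_\pm$ and its values on the two
axes.  Hence this part has at most
$C^N\{\sum_{j\le c_0N^2}\binom{N^2}{j}\}^2$ elements, and its measure is at
most $e^{-cN^2}$ if $c_0$ is small.
\end{proof}

We can now prove Theorem \ref{thm:main}.  Kill the process $h_t$ at rate
$N^{10}$ while it is in $\cB_t$, and let $f_t$ be the law of the surviving
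part.  Since $L_N$ is symmetric,
$$
\partial_tf_t=N^4L_Nf_t-N^{10}1_{\cB_t}f_t,\qquad f_0=\nu^N.
$$
Let $k(t)=N^{10}\int_0^tf_{t'}(\cB_{t'})dt'$ be the probability of being killed
by time $t$, and let
$$
H(t)=N^{-2}\sum_hf_t(h)\log\frac{f_t(h)}{\Psi_t(h)}.
$$
By \eqref{eq:ini}, $H(0)\le C\e$.  By approximation we may assume that $f_0>0$
on $\Omega$.  The entropy inequality and Lemma \ref{lem:Psi} give
\begin{equation}\label{eq:HY}
c_1E_{f_t}[Y]\le H(t)+C\e.
\end{equation}

The derivative of $H$ has three parts.  The first comes from the generator.
For $x\in\Add(\zeta)$, the value of $\log(f_t/\Psi_t)$ at $\zeta+1_x$ is
$\log g_\zeta(x)$, up to a term independent of $x$.  Since $\Delta_1n_\zeta$
vanishes off $\Add(\zeta)$ and has sum zero, this part equals
\begin{align*}
N^2\sum_\zeta\sum_{x\in\T_N}\Delta_1n_\zeta(x)\log g_\zeta(x)
&=-N^2\sum_\zeta\sum_x\sum_{y:\,y\sim x}e^{M(x)}g_\zeta(x)
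\log\frac{g_\zeta(x)}{g_\zeta(y)}\\
&\le[G]-\cD.
\end{align*}
Here we used $\xi\log(\xi/\xi')\ge\xi-\xi'+(\sqrt\xi-\sqrt{\xi'})^2$ and
$e^M\ge1/2$.  The second part comes from $\partial_t\log\Psi_t$.  Since
$\frac d{dt}F(\psi)=\int m\,\partial_t\psi$, it equals
$-E_{f_t}\lan u\,\partial_tm\ran+O(1/N)$.  The third part comes from the
killing.  We use $\xi\log(\xi/\xi')\ge\la\xi-e^\la\xi'$ with $\la=c_1a^4N^2/4$,
and Lemma \ref{lem:Psi}, to get
$$
-N^8\sum_{\cB_t}f_t\Big(\log\frac{f_t}{\Psi_t}+1\Big)
\le-\frac{c_1}4a^4N^{10}f_t(\cB_t)+e^{-N}.
$$
Add the three parts and apply Proposition \ref{prop:repl}.  The terms
$N^{-1/2}\cD$ and $N^4f_t(\cB_t)$ in $\err$ are absorbed by the first and the
third part.  With \eqref{eq:HY}, we obtain for almost every $t$
$$
H'(t)+ca^4k'(t)\le C\big(H(t)+\e^{1/3}\big).
$$
Gronwall's lemma and \eqref{eq:HY} now show that
\begin{equation}\label{eq:final}
\sup_{0\le t\le T}E_{f_t}[Y]+a^4k(T)\le C\e^{1/3}.
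\end{equation}
Since $Y$ is bounded, the process without killing satisfies
$\mathbb{E}^N_{\nu^N}[Y]\le Ca^{-4}\e^{1/3}$ at every time.  By
\eqref{eq:poincare}, this proves \eqref{eq:rate}.

Finally, the total jump rate is at most $6N^6$, so that a jump occurs in a
given time interval of length $N^{-8}$ with probability at most $6N^{-2}$.  By
the strong Markov property, if $Y$ reaches $2a^4$ before time $T-N^{-8}$, the
process is killed before time $T$ with probability at least $1/2$.  Hence
$\sup_{t\le T}Y\le3a^4$ outside an event of probability at most
$2k(T)+6N^{-2}$, which tends to $0$ by \eqref{eq:final}.  By
\eqref{eq:poincare}, $\sup_{t\le T}\|u\|_\infty\to0$ in probability, and
Theorem \ref{thm:main} is proved.

\end{document}
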